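\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ws}{\mathrm{ws}}
\newcommand{\sss}{\mathrm{ss}}

\begin{document}
\title[The Kaplan--Yorke formula under dominated splitting]{The Kaplan--Yorke formula for three-dimensional hyperbolic attractors with dominated splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider hyperbolic attractors of $C^\infty$ diffeomorphisms in dimension three whose stable bundle has a dominated splitting. We show that either the sum of the unstable and the strong stable bundle is $C^\infty$ along the unstable manifolds, or every equilibrium state of a H\"older potential has the largest dimension allowed by its entropy and Lyapunov exponents. The first alternative occurs only for a closed, nowhere dense set of diffeomorphisms. This proves the Kaplan--Yorke conjecture for this class of attractors. As an example, we treat the attracting torus of Kaplan, Mallet-Paret and Yorke.
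\end{abstract}

\maketitle

\section{Introduction and Statements}

We start with the class of systems to be studied; see Bowen \cite{Bowen} for the background. Throughout, $f$ is a $C^\infty$ diffeomorphism of a closed three-dimensional Riemannian manifold.

\begin{definition}\label{def:att}
Let $U$ be an open set with $f(\overline U)\subset U$, and suppose that $f$ is topologically transitive on $\Lambda=\bigcap_{n\ge0}f^n(U)$. We call $\Lambda$ a \textnormal{hyperbolic attractor with dominated splitting} if the tangent bundle over $\Lambda$ is a sum $E^u\oplus E^{\ws}\oplus E^{\sss}$ of continuous invariant line bundles such that, in a suitable metric and at every point of $\Lambda$,
$$
\|Df|E^{\sss}\|<\|Df|E^{\ws}\|<1<\|Df|E^u\|.
$$
\end{definition}

This property persists under $C^1$-small perturbations. It is enjoyed by Smale's solenoids with two different contraction rates, and by the automorphisms of $\T^3$ with two contracting eigenvalues of different moduli.

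Let $\mu$ be the equilibrium state of a H\"older continuous potential on $\Lambda$. We denote its entropy by $h$ and its Lyapunov exponents by $\chi_u>0>-\chi_{\ws}>-\chi_{\sss}$. By Barreira, Pesin and Schmeling \cite{BPS}, $\log\mu(B(z,r))/\log r$ converges to a constant $\dim\mu$ for $\mu$-a.e.\ $z$, as $r\to0$. The most important equilibrium state is the SRB measure, which describes Lebesgue almost every orbit in $U$ and satisfies $h=\chi_u$. Its \emph{Lyapunov dimension} is
$$
\dim_L\mu=\begin{cases}1+\chi_u/\chi_{\ws},&\text{if }\chi_u\le\chi_{\ws},\\ 2+(\chi_u-\chi_{\ws})/\chi_{\sss},&\text{otherwise.}\end{cases}
$$
Kaplan and Yorke \cite{KY}, see also \cite{FKYY}, conjectured that the natural measure of a typical attractor has dimension equal to its Lyapunov dimension.

Ledrappier \cite{Led} showed that the Lyapunov dimension is an upper bound. Young \cite{Young} proved equality on surfaces, and Ledrappier and Young \cite{LYrandom} proved it for sufficiently random compositions of diffeomorphisms. For a single diffeomorphism, the theory of \cite{LY} gives equality if there is just one negative exponent. With two distinct negative exponents it leaves one quantity undetermined, namely the dimension of the projection of $\mu$ along the strong stable leaves inside a stable manifold. This dimension can be smaller than expected, as in the product of a toral automorphism with a weak contraction of the line.

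The projection has mostly been studied for skew products. We mention Alexander and Yorke \cite{AY}, Tsujii \cite{Tsujii}, Gr\"oger and Hunt \cite{GH} and Ren \cite{Ren} for baker's maps and solenoidal attractors, and Mohammadpour, Przytycki and Rams \cite{MPR} for thin solenoids under a transversality condition. For invariant graphs over hyperbolic maps, Kaplan, Mallet-Paret and Yorke \cite{KMY} and D\'iaz, Gelfert, Gr\"oger and J\"ager \cite{DGGJ} computed the box dimension.

Closest to our method are the applications of Hochman's inverse theorem \cite{Hochman} to planar problems. B\'ar\'any, Hochman and Rapaport \cite{BHR} used it for self-affine measures. Ren and Shen \cite{RS} used it to show that a Weierstrass-type function with integer base and analytic generator is either analytic or has a graph of the expected dimension. That dichotomy was recently extended to real bases \cite{Wreal}, and to finite smoothness by Li, Pan, Tong and Xu \cite{LPTX}, as part of their study of surface repellers and non-linear planar iterated function systems. To our knowledge, the Kaplan--Yorke conjecture has remained open for the attractors of Definition~\ref{def:att}, even near a linear automorphism of $\T^3$.

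Our reduction resembles the way in which B\'ar\'any, Kiss and Kolossv\'ary \cite{BKK} analyse self-affine curves. Under dominated splitting, a chord is contracted at the rate of a scalar H\"older cocycle, unless it points in a strong stable direction. So the problem separates into a scalar one, governed by Gibbs measures, and a geometric one about the exceptional chords. A similar separation holds for the chords of the stable slices of $\Lambda$. Two difficulties arise. The slice changes with the unstable coordinate, so the projected measure has no exact convolution structure, and we have no separation or transversality assumption. We resolve the first by an entropy count that forces approximate independence. For the second, we show that the exceptional chords can persist along unstable manifolds only if the following condition fails.

\begin{definition}\label{def:nondeg}
We call $\Lambda$ \textnormal{degenerate} if the restriction of the plane field $E^u\oplus E^{\sss}$ to each unstable manifold in $\Lambda$ is $C^\infty$, and \textnormal{non-degenerate} otherwise.
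\end{definition}

The regularity of this plane field along unstable leaves is measured by the templates of Tsujii and Zhang \cite{TZ} and of Eskin, Potrie and Zhang \cite{EPZ}, who used it for mixing and for measure rigidity. Our results are as follows.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a non-degenerate hyperbolic attractor with dominated splitting. Then every equilibrium state $\mu$ of a H\"older potential on $\Lambda$ satisfies
\begin{equation}\label{eq:main}
\dim\mu=\frac{h}{\chi_u}+\min\left\{\frac{h}{\chi_{\ws}},\ 1+\frac{h-\chi_{\ws}}{\chi_{\sss}}\right\}.
\end{equation}
\end{theorem}

For an open set $U$, let $\mathcal U$ be the set of $C^\infty$ diffeomorphisms for which $U$ defines an attractor as in Definition~\ref{def:att}, with the $C^\infty$ topology.

\begin{theorem}\label{thm:generic}
The diffeomorphisms with non-degenerate attractor form an open and dense subset of $\mathcal U$.
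\end{theorem}

Putting $h=\chi_u$ in \eqref{eq:main}, we obtain the conjectured formula.

\begin{corollary}\label{cor:KY}
For every $f$ in an open and dense subset of $\mathcal U$, the SRB measure satisfies $\dim\mu=\dim_L\mu$.
\end{corollary}

\begin{remark}
We assume no skew product structure, no bunching and no regularity of the holonomies. We do use domination and $C^\infty$ smoothness. In particular, we make no claim about attractors whose two-dimensional stable bundle has no dominated splitting.
\end{remark}

The paper has four more sections. Section~\ref{sec:scalar} reduces the problem to a scalar cocycle. Section~\ref{sec:entropy} shows that if the projected measure has dimension less than one, then the projections in nearby stable manifolds essentially determine each other. Theorems~\ref{thm:main} and \ref{thm:generic} are proved in Section~\ref{sec:nondeg}, and Section~\ref{sec:example} is devoted to the example of \cite{KMY}.

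\section{Projected measures under dominated splitting}\label{sec:scalar}

All logarithms are to base $2$. The constants $C$, and those implied by $O(\cdot)$ and $\asymp$, may change from line to line.

Fix a Markov partition $\{R_a\}$ of $\Lambda$ with small diameter, and let $\pi\colon\Sigma\to\Lambda$ be the coding by the associated subshift of finite type. We write $\sigma$ for the shift, $T=\sigma^{-1}$, and $x=(x^-,x^+)$, where $x^-=(x_j)_{j<0}$ is the past and $x^+=(x_j)_{j\ge0}$ the future. The lift of $\mu$ to $\Sigma$ is a Gibbs measure, which we also denote by $\mu$. We use the following standard facts, see \cite{Bowen}. Almost no point lies in two rectangles. Given $x_0,\dots,x_L$, each admissible continuation of length $q$ has probability at least $C^{-q}$. The conditional laws $\mu_\omega$ of $x^-$ given $x^+=\omega$ can be chosen so that
\begin{equation}\label{eq:product}
\mu_\omega\le C\mu_{\omega'}\quad\text{whenever }\omega_0=\omega_0'.
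\end{equation}
Finally, since $\Lambda$ is an attractor, each unstable fibre $\{\pi y:y_j=x_j\text{ for }j\le0\}$ contains an open arc of $W^u(\pi x)$.

We first construct a coordinate transverse to the strong stable leaves. This is the usual non-stationary linearisation. Let $\ell_x$ be a linear functional of norm one on $E^{\ws}\oplus E^{\sss}$ at $\pi x$ with kernel $E^{\sss}$, its sign being chosen continuously on each rectangle. The bundles are H\"older continuous, so the relation $\ell_{\sigma x}\circ Df=\lambda(x)\ell_x$ defines a H\"older function $\lambda$. Put $\lambda_n(x)=\lambda(x)\cdots\lambda(\sigma^{n-1}x)$. By domination and bounded distortion, the first two derivatives of $f^n$ on $W^s_{\mathrm{loc}}(\pi x)$ are $O(|\lambda_n(x)|)$. Using the exponential maps of the stable manifolds, define
$$
\Phi_x(z)=\lim_{n\to\infty}\lambda_n(x)^{-1}\,\ell_{\sigma^nx}\big(\exp^{-1}_{f^n\pi x}f^nz\big),\qquad z\in W^s_{\mathrm{loc}}(\pi x).
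$$
Two consecutive terms differ by $\lambda_{n+1}(x)^{-1}Q_n\circ f^n$, where $Q_n$ vanishes to second order at $f^n\pi x$. This difference is $O(|\lambda_n(x)|)$ in $C^2$. Hence the $\Phi_x$ are uniformly $C^2$, with $\Phi_x(\pi x)=0$ and $D\Phi_x(\pi x)=\ell_x$. The strong stable leaves contract faster than $\lambda_n(x)$, so they are the level sets of $\Phi_x$. The definition gives
\begin{equation}\label{eq:Phi}
\Phi_{\sigma x}\circ f=\lambda(x)\Phi_x,\qquad \Phi_x=\Phi_x(\pi y)+J(x,y)\Phi_y\quad\text{if }y^+=x^+,
\end{equation}
where $J(x,y)=\lim_n\lambda_n(y)/\lambda_n(x)\asymp1$. Both $J(x,y)$ and $\Phi_x(\pi y)$ are H\"older in $(x,y)$. Indeed, to compare two pairs that agree in the positions $-k,\dots,k$, stop the limits at a small multiple of $k$.

Let $o(x)$ be a sequence with future $x^+$ and a past that depends only on $x_0$. Our basic function is
$$
F(x)=\Phi_{o(x)}(\pi x).
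$$
Applying \eqref{eq:Phi} at the point $\hat x=\sigma o(Tx)$, we get $F=c+\rho\cdot F\circ T$, where
$$
c(x)=\Phi_{o(x)}(\pi\hat x),\qquad \rho(x)=J(o(x),\hat x)\lambda(o(Tx))=\lambda(Tx)\frac{J(o(x),x)}{J(o(Tx),Tx)}.
$$
These two functions depend only on $(x_j)_{j\ge-1}$. By iteration,
\begin{equation}\label{eq:affine}
F=c_k+\rho_k\cdot F\circ T^k,\qquad|\rho_k(x)|\asymp|\lambda_k(T^kx)|,
\end{equation}
where $c_k$ and $\rho_k=\prod_{i<k}\rho\circ T^i$ depend only on $(x_j)_{j\ge-k}$. Since $F$ and $\rho$ are H\"older, there is $\kappa>0$ such that, if $x_j=x'_j$ for all $j\le L$, then uniformly in $k\ge0$
\begin{equation}\label{eq:close}
F(T^kx')-F(T^kx)=O(2^{-\kappa L}),\qquad\rho_k(x')/\rho_k(x)=1+O(2^{-\kappa L}).
\end{equation}

For a discrete random variable $Y$ and a $\sigma$-algebra $\GG$, the information $I(Y|\GG)$ is minus the logarithm of the conditional probability of the observed value. Its expectation is the entropy $H(Y|\GG)$. Let
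$$
h_*=H(x_{-1}\,|\,x^+,F),\qquad\alpha=\frac{h-h_*}{\chi_{\ws}},
$$
$$
Z_r(x)=\mu_{x^+}\{y^-:|F(y^-,x^+)-F(x)|\le r\}.
$$
By \eqref{eq:affine}, knowing $(x_j)_{j\ge-k}$ and $F$ is the same as knowing $(T^kx)^+$ and $F\circ T^k$. So the chain rule gives
\begin{equation}\label{eq:fibre}
H\big(x_{-2n},\dots,x_{-n-1}\,\big|\,(x_j)_{j\ge-n},F\big)=nh_*.
\end{equation}
The proof of the next proposition follows Ledrappier and Young \cite{LY} and Feng and Hu \cite{FH}.

\begin{prop}\label{prop:exact}
For $\mu$-a.e.\ $x$ we have $\lim_{r\to0}\log Z_r(x)/\log r=\alpha$. In particular, $\alpha\le\min\{1,h/\chi_{\ws}\}$.
\end{prop}

\begin{proof}
Let $g(x)=\mu_{x^+}\{y_{-1}=x_{-1}\}$, so that $-\int\log g\,d\mu=h$. Let $p_r(x)$ be the probability of the same event, conditioned on the event that defines $Z_r(x)$. By \eqref{eq:affine},
$$
Z_r(x)p_r(x)=g(x)Z_{r/|\rho(x)|}(Tx).
$$
Put $r_n(x)=2\|F\|_\infty|\rho_n(x)|$. Then $Z_{r_0}=1$, and therefore
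$$
\log Z_{r_n(x)}(x)=\sum_{k=0}^{n-1}\big(\log g(T^kx)-\log p_{r_{n-k}(T^kx)}(T^kx)\big).
$$
By differentiation of measures on the line, $-\log p_r\to I(x_{-1}|x^+,F)$ almost everywhere, and $\sup_r(-\log p_r)$ is integrable, see \cite[Proposition~3.5]{FH}. Maker's ergodic theorem \cite{Maker} says that $\frac1n\sum_{k<n}u_{n-k}\circ T^k\to\int u\,d\mu$ a.e.\ whenever $u_n\to u$ a.e.\ and $\sup_n|u_n|$ is integrable. Thus $-\frac1n\log Z_{r_n}\to h-h_*$. Since $-\frac1n\log r_n\to\chi_{\ws}$, the limit is $\alpha$. It is at most $1$, being the dimension of a measure on the line.
\end{proof}

\begin{lemma}\label{lem:reduction}
If $\alpha=1$ or $h_*=0$, then \eqref{eq:main} holds.
\end{lemma}

\begin{proof}
In both cases $\alpha=\min\{1,h/\chi_{\ws}\}$. By \cite{LY}, the conditional measures of $\mu$ on the unstable, strong stable and stable manifolds have dimensions $h/\chi_u$, $\gamma_{\sss}$ and $\gamma_{\sss}+\gamma_{\ws}$ respectively, where
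$$
h=\gamma_{\sss}\chi_{\sss}+\gamma_{\ws}\chi_{\ws},\qquad0\le\gamma_{\sss},\gamma_{\ws}\le1.
$$
In particular, $\gamma_{\ws}\le\alpha$. The pointwise dimension of a planar measure is at least that of its projection to a coordinate axis plus that of its conditional measures on the fibres \cite[Lemma~11.3.1]{LY}. We apply this in a chart of $W^s_{\mathrm{loc}}$ having $\Phi_{o(x)}$ as one coordinate. Proposition~\ref{prop:exact} then gives $\gamma_{\ws}\ge\alpha$. So the stable dimension is $\alpha+(h-\alpha\chi_{\ws})/\chi_{\sss}$, which is the minimum in \eqref{eq:main}. By \cite{BPS}, $\dim\mu$ is the sum of the stable and unstable dimensions.
\end{proof}

We also need a finite scale version of Proposition~\ref{prop:exact}. For a real random variable $Y$, write $[Y]_n=\lfloor2^nY\rfloor$. Let $\FF_0$ be generated by $x^+$ and possibly by some auxiliary random variables, which are independent of $x^-$ given $x^+$. Define the stopping time $\tau_j=\min\{k\ge0:|\rho_k|\le2^{-j}\}$. Let $\FF^j$ be generated by $\FF_0$ and the word $x_{-\tau_j}\cdots x_{-1}$. These $\sigma$-algebras increase with $j$.

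\begin{lemma}\label{lem:info}
We have $\E\big|I([F]_n|\FF_0)-\alpha n\big|=o(n)$. Moreover, there is a sequence $\eta(l)\to0$ such that
\begin{equation}\label{eq:lower}
\E\big(\alpha l-I([F]_{j+l}\,|\,\GG)\big)_+\le\eta(l)\,l
\end{equation}
for all $j\ge0$, $l\ge1$, and every $\sigma$-algebra $\GG$ that contains $\FF_0$ and is contained in the one generated by $\FF^j$ and $[F]_j$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:exact}, $I([F]_n|\FF_0)/n\to\alpha$ almost surely. The sequence is uniformly integrable because $[F]_n$ takes $O(2^n)$ values. This proves the first claim.

Since $|\rho_{\tau_j}|\asymp2^{-j}$, equation \eqref{eq:affine} gives
$$
I([F]_{j+l}\,|\,\FF^j)\ge-\log Z_{C2^{-l}}(T^{\tau_j}x).
$$
The density of the law of $T^{\tau_j}x$ with respect to $\mu$, at a point $y$, is the number of $k$ with $\tau_j(\sigma^ky)=k$. Every such $k$ satisfies $|\lambda_k(y)|\asymp2^{-j}$, so the density is bounded uniformly in $j$. Proposition~\ref{prop:exact} and bounded convergence now give \eqref{eq:lower} for $\GG=\FF^j$.

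Adding $[F]_j$ to the conditioning lowers the information by $I([F]_j|\FF^j)$, which has bounded expectation. Finally, if $\GG\subset\GG'$, then $\E\,2^{I(Y|\GG')-I(Y|\GG)}\le1$, and so $\E(I(Y|\GG')-I(Y|\GG))_+\le2$. Both losses can be absorbed in $\eta(l)l$.
\end{proof}

\section{Entropy of projections in nearby stable manifolds}\label{sec:entropy}

For a probability measure $\nu$ on $\R$, let $H_l(\nu)$ be its entropy with respect to the dyadic intervals of length $2^{-l}$. A \emph{level $i$ component} of $\nu$ is obtained by choosing a dyadic interval of length $2^{-i}$ according to $\nu$, conditioning on it, and rescaling it to $[0,1)$.

\begin{theorem}[{\cite[Theorem~2.7]{Hochman}}]\label{thm:hochman}
For every $\eps>0$ and integer $q\ge1$ there is $\delta>0$ such that the following holds for all large $l$. If $\nu_1,\nu_2$ are probability measures on $[0,1)$ with $H_l(\nu_1*\nu_2)<H_l(\nu_1)+\delta l$, then there are disjoint sets $S_1,S_2\subset\{1,\dots,l\}$ with $|S_1\cup S_2|>(1-\eps)l$ such that
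\begin{enumerate}
\item for $i\in S_1$, a level $i$ component of $\nu_1$ has $H_q>(1-\eps)q$ with probability greater than $1-\eps$,
\item for $i\in S_2$, a level $i$ component of $\nu_2$ has $H_q<\eps q$ with probability greater than $1-\eps$.
\end{enumerate}
\end{theorem}

We use it in a form that can be averaged. Let $D(\nu_1)$ be the sum over $1\le i\le l$ of the probability that a level $i$ component of $\nu_1$ has $H_q>(1-\eps)q$.

\begin{lemma}\label{lem:linear}
If $\eps<1/2$, then for all large $l$ and all $\nu_1,\nu_2$ on $[0,1)$,
$$
H_l(\nu_1*\nu_2)\ge H_l(\nu_1)+\delta\big(H_l(\nu_2)-2D(\nu_1)-4\eps l\big)-O(1),
$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
As $H_l(\nu_2)\le l$, we may assume that Theorem~\ref{thm:hochman} applies. Then $|S_1|\le2D(\nu_1)$. Up to an error $O(q)$, the entropy $H_l(\nu_2)$ is the sum over $i\le l$ of the mean of $H_q/q$ on the level $i$ components. Thus $H_l(\nu_2)\le|S_1|+3\eps l+O(q)$, and the bracket is non-positive for large $l$. It remains to note that $H_l(\nu_1*\nu_2)\ge H_l(\nu_1)-O(1)$, by concavity.
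\end{proof}

Given $x$, choose a second future $\omega'$ according to the conditional law of $x^+$ given $x_0,\dots,x_L$, independently of everything else. We call $\omega'$ an \emph{$L$-copy} of $x^+$ and include it in $\FF_0$. Put $F'=F(x^-,\omega')$. Thus $F$ and $F'$ are the coordinates of the same unstable leaf in two nearby stable manifolds.

\begin{prop}\label{prop:two}
Suppose that $\alpha<1$. Then for every $K\ge1$,
$$
\max_{N\le KL}H\big([F']_N\,\big|\,[F]_N,\FF_0\big)=o(L)\qquad\text{as }L\to\infty.
$$
\end{prop}

\begin{proof}
All entropies in this proof are conditioned on $\FF_0$. By \eqref{eq:product}, the law of $(x^-,\omega')$ is at most $C\mu$, and $I([F']_n|\FF_0)$ differs by $O(1)$ from the value of $I([F]_n|x^+)$ at that point. Hence Lemma~\ref{lem:info} gives
\begin{equation}\label{eq:total}
H([F]_n)=\alpha n+o(L),\qquad H([F']_n)=\alpha n+o(L)\qquad\text{for }n\le2KL.
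\end{equation}

Fix $0<\eps<(1-\alpha)/2$, and then $q$ with $2\eta(q)<\eps(1-\alpha)$. Take $\delta$ from Theorem~\ref{thm:hochman}, and fix $l$ large in terms of $\eps,q,\delta$. We claim that if $m\le\kappa L$ is a multiple of $l$ and $n+m\le KL$, then
\begin{equation}\label{eq:window}
H\big([F']_{n+m}\,\big|\,[F']_n,[F]_{n+m}\big)\le7\eps m+o(L),
\end{equation}
uniformly in $n$ and $m$. Apart from fewer than $l$ levels, $[0,N]$ can be split into boundedly many such ranges $[n,n+m]$. So the claim and the chain rule bound the entropy in the proposition by $7\eps KL+o(L)$, which suffices.

Let $\tau=\tau_n(x)$ and $V=c_\tau(x^-,\omega')-c_\tau(x)$. Then $V$ is $\FF^n$-measurable, and by \eqref{eq:affine} and \eqref{eq:close},
\begin{equation}\label{eq:sum}
F'=F+V+O(2^{-n-m}).
\end{equation}
Write $X_j=[F]_j$ and $V_j=[V]_j$, and let $\cA_j$ be generated by $\FF_0,X_j,V_j$. Below, $j$ runs through $n,n+l,\dots,n+m-l$. On an atom of $\cA_j$, let $\nu_1$ and $\nu_2$ be the conditional laws of $2^jF-X_j$ and $2^jV-V_j$. Let $\iota_j$ be the mutual information of $X_{j+l}$ and $V_{j+l}$ on this atom.

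\emph{Step 1: $F$ and $V$ are almost independent at most scales.} By \eqref{eq:total} and \eqref{eq:lower},
\begin{equation}\label{eq:squeeze}
\alpha m-o(L)\le H(X_{n+m}|X_n,\FF^n)\le H(X_{n+m}|X_n)\le\alpha m+o(L).
\end{equation}
As $V$ is $\FF^n$-measurable, the mutual information of $X_{n+m}$ and $V_{n+m}$ given $\cA_n$ is $o(L)$. By the chain rule, it is at least $\sum_j\E\iota_j$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:indep}
\sum_j\E\sqrt{\iota_j}=o(L).
\end{equation}

\emph{Step 2: the components of $\nu_1$ rarely have full entropy.} For $j<t\le j+l$, let $h_t$ be the entropy of the conditional law of $X_{t+q}$ given $\FF_0,X_t,V_j$. This is $H_q$ of a level $t-j$ component of $\nu_1$. By \eqref{eq:lower} and Jensen's inequality, $\E(\alpha q-h_t)_+\le\eta(q)q$. On the other hand, by \eqref{eq:total},
$$
\sum_{t=n+1}^{n+m}\E h_t\le\sum_{t=n+1}^{n+m}\big(H(X_{t+q})-H(X_t)\big)=\alpha qm+o(L).
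$$
Thus $\sum_t\E(h_t-\alpha q)_+\le\eta(q)qm+o(L)$. If $h_t>(1-\eps)q$, then $h_t-\alpha q>(1-\alpha)q/2$. So Markov's inequality gives
\begin{equation}\label{eq:D}
\sum_j\E D(\nu_1)\le\eps m+o(L).
\end{equation}

\emph{Step 3: the inverse theorem.} On an atom of $\cA_j$, Pinsker's inequality shows that the law of $(X_{j+l},V_{j+l})$ is within $\sqrt{\iota_j}$ of the product of its marginals, in total variation. The sum $X_{j+l}+V_{j+l}$ takes at most $2^{l+1}$ values there, and differs from $[F+V]_{j+l}$ by $0$ or $1$. Consequently,
$$
H([F+V]_{j+l}\,|\,\cA_j)\ge\E H_l(\nu_1*\nu_2)-(l+1)\E\sqrt{\iota_j}-O(1).
$$
We sum over $j$ and apply Lemma~\ref{lem:linear}, \eqref{eq:indep} and \eqref{eq:D}. This gives
\begin{multline*}
\sum_jH([F+V]_{j+l}|\cA_j)\ge\sum_jH(X_{j+l}|\cA_j)\\+\delta\Big(\sum_jH(V_{j+l}|\cA_j)-6\eps m\Big)-O(m/l)-o(L).
\end{multline*}
Given $\cA_j$, the variable $[F+V]_j$ has at most two values. Hence, by \eqref{eq:total} and \eqref{eq:sum}, the left hand side is at most
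$$
H([F+V]_{n+m}\,|\,[F+V]_n)+m/l\le\alpha m+m/l+o(L).
$$
The first sum on the right is at least $H(X_{n+m}|X_n,\FF^n)$, which is at least $\alpha m-o(L)$ by \eqref{eq:squeeze}. If $l$ was chosen large enough, we conclude that
$$
H(V_{n+m}\,|\,V_n,X_{n+m})\le\sum_jH(V_{j+l}|\cA_j)\le7\eps m+o(L).
$$
By \eqref{eq:sum}, the left hand side differs from that of \eqref{eq:window} by $O(1)$.
\end{proof}

\section{Non-degenerate attractors}\label{sec:nondeg}

We recall two more standard facts. First, the unstable manifolds have affine parametrisations $\gamma_z\colon\R\to W^u(z)$, see \cite{KK}. These satisfy $\gamma_z(0)=z$, $\|\gamma_z'(0)\|=1$ and
$$
f(\gamma_z(s))=\gamma_{fz}\big(\pm\|Df|E^u(z)\|\,s\big).
$$
Up to orientation, they depend continuously on $z$ in the $C^\infty$ topology. We call $\gamma_z|_{[-1,1]}$ the \emph{unit arc} at $z$. Our rectangles are so small that the unstable fibre through $z$ lies in this arc. Second, $E^u\oplus E^{\ws}$ is $C^\infty$ along unstable manifolds, with uniform bounds on all derivatives. This is the $C^r$ section theorem \cite{HPS}, since the graph transform contracts the fibres and expands the base. All these objects vary continuously with $f$, and the bounds are locally uniform in $f$.

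Along an unstable arc, choose a continuous orthonormal frame $e_1,e_2$ of $(E^u)^\perp$ with $e_1\in E^u\oplus E^{\ws}$. Define the \emph{slope} $B$ by
$$
E^u\oplus E^{\sss}=E^u\oplus\R(Be_1+e_2).
$$
It is bounded and, up to the choice of signs, continuous on $\Lambda$. Degeneracy means that $B$ is $C^\infty$ along every unstable arc. Modulo $E^u$, the matrix of $Df$ in these frames is triangular. Therefore
\begin{equation}\label{eq:B}
B=a^{-1}B\circ f-\psi,
\end{equation}
where $a$, $a^{-1}$ and $\psi$ are uniformly $C^\infty$ along unstable arcs.

For the unit arc $\Gamma$ at a point $z$, put $\Gamma_j=f^{-j}\circ\Gamma$ and $U_j=\|Df^{-j}|E^u(z)\|^{-1}$. Then $U_j$ grows exponentially, and $\Gamma_j(s)=\gamma_{f^{-j}z}(\pm s/U_j)$.

\begin{lemma}\label{lem:renorm}
There is an integer $k_0$ such that for every unit arc $\Gamma$ and every $L\ge1$,
$$
A\cdot B\circ\Gamma_L=P+R+b\cdot B\circ\Gamma.
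$$
Here $A$ is a number with $|A|\le2^{CL}$ and $|A|U_L^{-k_0}\le C2^{-L}$, and $P$ is a polynomial of degree less than $k_0$. For every $m$, the functions $R$, $b$ and $1/b$ are bounded in $C^m[-1,1]$, uniformly in $\Gamma$ and $L$.
\end{lemma}

\begin{proof}
Let $A_j=\prod_{i=1}^ja(\Gamma_i(0))$ and $b_j=\prod_{i=j+1}^La(\Gamma_i(0))/a\circ\Gamma_i$. Iterating \eqref{eq:B}, we obtain
$$
A_L\cdot B\circ\Gamma_L=b_0\cdot B\circ\Gamma-\sum_{j=1}^LA_j\,b_j\cdot\psi\circ\Gamma_j.
$$
The functions $\log b_j$ are uniformly bounded, and their $m$th derivatives are $O(\sum_{i>j}U_i^{-m})=O(U_j^{-m})$ for $m\ge1$. Hence the $m$th derivative of the $j$th summand is $O(|A_j|U_j^{-m})$. Since $|A_j|\le2^{Cj}$, we may choose $k_0$ with $|A_j|U_j^{-k_0}\le C2^{-j}$. Then each derivative of the sum of order at least $k_0$ is uniformly bounded. Take $A=A_L$ and $b=b_0$. Split the negative of the sum into its Taylor polynomial $P$ at $0$, of degree less than $k_0$, and the remainder $R$.
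\end{proof}

\begin{lemma}\label{lem:arc}
If $B$ is $C^\infty$ on one open unstable arc, then $\Lambda$ is degenerate. In this case $\|B\circ\Gamma\|_{C^m}\le C_m$ for all unit arcs $\Gamma$ and all $m$, with constants that are locally uniform in $f$.
\end{lemma}

\begin{proof}
By transitivity, the arc contains a point $z$ whose forward orbit is dense in $\Lambda$. Apply Lemma~\ref{lem:renorm} to the unit arc $\Gamma$ at $f^Lz$. For $m\ge k_0$, the $m$th derivative of $R+b\cdot B\circ\Gamma$ equals that of $A\cdot B\circ\Gamma_L$. This is $O(|A|U_L^{-m})$, so it is at most $1$ for large $L$. As $R+b\cdot B\circ\Gamma$ is also bounded, interpolation bounds its $C^m$ norm, and hence that of $B\circ\Gamma$. The bound depends only on $\|B\|_\infty$ and the constants of Lemma~\ref{lem:renorm}. Every unit arc is a limit of such arcs, so the Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

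Next, we show that a dimension drop produces two distinct unstable leaves which are joined, at many places, by chords pointing almost in the strong stable direction.

\begin{lemma}\label{lem:chords}
Suppose that $\alpha<1$ and $h_*>0$. Then there is an integer $C_1$ with the following property. For all positive integers $K_0,K,q$ and all large $L$, writing $n=K_0L$ and $N=KL$, there are futures $\omega^0,\dots,\omega^r$ and pasts $y,y'$ such that
\begin{enumerate}
\item[(a)] the $\omega^i$ agree in the positions $0,\dots,L$, and every admissible word of length $q$ starting with $\omega^0_L$ is a prefix of some $\sigma^L\omega^i$,
\item[(b)] $y$ and $y'$ agree in the positions $-n,\dots,-1$, and the distance between $\pi(y,\omega^0)$ and $\pi(y',\omega^0)$ is at least $2^{-C_1n}$,
\item[(c)] $|F(y,\omega^i)-F(y',\omega^i)|\le2^{-N}$ for every $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
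By Fano's inequality there is $\eps>0$ such that a random symbol has conditional entropy less than $h_*/2$, given any guess that is wrong with probability at most $2\eps$. Choose $\delta>0$ such that, with probability at least $1-\eps$, the point $\pi x$ is at distance more than $\delta$ from all rectangles other than $R_{x_0}$. Choose $C_1$ such that $2^{-C_1n}\mathrm{Lip}(f^{-1})^{2n}<\delta$ for all $n\ge1$.

Let $\omega^0=x^+$, and let $\omega^1,\dots,\omega^r$ be independent $L$-copies of it. If $r$ is large in terms of $q$ and $\eps$, then (a) holds with probability at least $1-\eps$, for every $L$. Let $\GG$ be generated by these futures, the symbols $x_{-n},\dots,x_{-1}$, and the variables $[F(x^-,\omega^i)]_N$ for $0\le i\le r$. By Proposition~\ref{prop:two}, conditioning on the last $r$ of these variables lowers entropy by only $o(L)$. So \eqref{eq:fibre} gives
\begin{equation}\label{eq:many}
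H(x_{-2n},\dots,x_{-n-1}\,|\,\GG)\ge nh_*-o(L).
\end{equation}

Let $\tilde x$ be a conditionally independent copy of $x$ given $\GG$. The pasts $x^-$ and $\tilde x^-$ satisfy (c) and the first part of (b). If the conclusion fails for $L$, then $\pi\tilde x$ is within $2^{-C_1n}$ of $\pi x$ whenever (a) holds. In that event, $f^{-k}\pi\tilde x$ is within $\delta$ of $f^{-k}\pi x$ for all $0\le k\le2n$. Hence $\tilde x_{-k}\ne x_{-k}$ with probability at most $2\eps$, and
$$
H(x_{-k}|\GG)=H(x_{-k}|\GG,\tilde x_{-k})\le H(x_{-k}|\tilde x_{-k})<h_*/2.
$$
Summing over $n<k\le2n$ contradicts \eqref{eq:many} when $L$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:reduction} and \ref{lem:arc}, it is enough to assume that $\alpha<1$ and $h_*>0$, and to find an open unstable arc on which $B$ is $C^\infty$.

Let $\vartheta\in(0,1]$ be a H\"older exponent of $E^u$. Choose $c_1>0$ such that two sequences which agree in all positions $j\ge-n$ code points at distance $O(2^{-c_1n})$. Recalling that $n=K_0L$, we fix $K_0$, $K$ and an integer $k$, in this order, so that for large $L$
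\begin{equation}\label{eq:choice}
2^{CL}2^{-c_1\vartheta n}\le2^{-L},\qquad N=KL\ge2C_1n,\qquad U_L^{-k}\le2^{-2C_1n}.
\end{equation}
Here $C$ is the constant of Lemma~\ref{lem:renorm}, and the last inequality is required for every unit arc. For each $q$, apply Lemma~\ref{lem:chords} with some $L=L(q)\ge q$. The implied constants below do not depend on $q$.

Put $z_i=\pi(y,\omega^i)$ and $z_i'=\pi(y',\omega^i)$. Let $d_i$ be their distance and $d=\max_id_i$. By (b), we have $2^{-C_1n}\le d=O(2^{-c_1n})$. The points $z_i$ lie on one local unstable manifold $W$, and the points $z_i'$ on another one, $W'$. In a fixed chart around the rectangle, $W$ and $W'$ are graphs over the first coordinate axis, with uniformly bounded derivatives of every order. For $z\in W$, let $v(z)$ be the vector from $z$ to the point of $W'$ with the same first coordinate. Write $v=v_1e_1+v_2e_2$ modulo $E^u$. The functions $v_1$ and $v_2$ are uniformly $C^\infty$ on $W$.

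By (c) and \eqref{eq:Phi}, we have $\Phi_{(y,\omega^i)}(z_i')=O(2^{-N})$. So the chord $z_i'-z_i$ is within $O(2^{-N}+d_i^2)$ of $E^{\sss}(z_i)$. Further, $v(z_i)-(z_i'-z_i)$ is a chord of $W'$ of length $O(d_i)$, so it is within $O(d_i^{1+\vartheta})$ of $E^u(z_i)$. Since $2^{-N}\le d^2$, it follows that for large $q$
\begin{equation}\label{eq:aligned}
v_1(z_i)-B(z_i)v_2(z_i)=O(d^{1+\vartheta})\ \text{ for all }i,\qquad\max_i|v_2(z_i)|\ge d/C.
\end{equation}

Let $\Gamma$ be the unit arc at $f^Lz_0$. By (a), we can write $z_i=\Gamma_L(s_i)$ with $s_i\in[-1,1]$. Let $p_1,p_2$ be the Taylor polynomials of degree less than $k$ of $v_1\circ\Gamma_L$ and $v_2\circ\Gamma_L$. The remainders are $O(U_L^{-k})=O(d^2)$, so \eqref{eq:aligned} remains true with $p_1(s_i),p_2(s_i)$ in place of $v_1(z_i),v_2(z_i)$. Multiply its first part by $A$ and apply Lemma~\ref{lem:renorm}. For the polynomial $Q=Ap_1-Pp_2$ we obtain, using \eqref{eq:choice},
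\begin{equation}\label{eq:rational}
Q(s_i)-\big(R(s_i)+b(s_i)B(\Gamma(s_i))\big)p_2(s_i)=O(|A|d^{1+\vartheta})=O(2^{-L}d).
\end{equation}
Divide $Q$ and $p_2$ by the larger of their supremum norms on $[-1,1]$, which is at least $d/C$. The error in \eqref{eq:rational} becomes $O(2^{-L})$.

Now let $q\to\infty$. The degrees of $Q$ and $p_2$ are less than $k+k_0$. Along a subsequence, the following all converge: the sequences $\sigma^L(y,\omega^0)$, the arcs $\Gamma$ with their frames, the normalised polynomials $Q$ and $p_2$, and, in $C^\infty$, the functions $R$ and $b$. We keep the same letters for the limits. By (a), the points $\Gamma(s_i)$ become dense in an unstable fibre, and this fibre contains an open arc. So on some open interval
$$
Q=(R+b\cdot B\circ\Gamma)\,p_2.
$$
The polynomials $Q$ and $p_2$ are not both zero, hence $p_2\not\equiv0$. On a subinterval where $p_2$ does not vanish, $B\circ\Gamma=(Q/p_2-R)/b$ is $C^\infty$, as required.
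\end{proof}

The perturbation in the next proof is of the kind used by Hasselblatt and Wilkinson \cite{HW} to lower the regularity of invariant bundles.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Suppose that $f_j\to f$ in $\mathcal U$ and that each $f_j$ has a degenerate attractor. Every unit arc of $f$ is a limit of unit arcs of $f_j$, and the slopes along them converge uniformly. By the locally uniform bounds of Lemma~\ref{lem:arc}, the limit slope is $C^\infty$. Thus degeneracy is a closed condition.

Now let $f$ have a degenerate attractor. Take a periodic point $p$, of period $t$, and a compact unstable arc $W$ around $p$ with $f^{-t}W\subset W$. Put $Y=\bigcup_{j\ge0}f^{-j}W$, which is compact. Choose $z_1,z_2\in W\setminus\{p\}$ on different orbits, both homoclinic to the orbit of $p$. Let $w\notin Y$ be a forward iterate of $z_1$. Some ball around $w$ misses $Y$, the orbit of $z_2$ and the rest of the orbit of $z_1$.

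Let $g$ be a diffeomorphism supported in this ball, with $g(w)=w$, such that $Dg(w)$ is the identity on $E^u\oplus E^{\ws}$ and adds a small non-zero weak stable component to the vectors of $E^{\sss}$. We may take $g$ arbitrarily $C^\infty$-close to the identity. Put $\tilde f=f\circ g$, and let $\tilde B$ be its slope.

The bundles $E^u$ and $E^u\oplus E^{\ws}$ are determined by the derivative along backward orbits. So $W$ is an unstable arc for $\tilde f$ too, and the frames and the coefficients of \eqref{eq:B} along the backward orbit of $W$ are unchanged. The bundle $E^{\sss}$ is determined by the derivative along forward orbits. So $\Delta=\tilde B-B$ satisfies
$$
\Delta(z_1)\ne0,\qquad\Delta(z_2)=0,\qquad\Delta\circ f=a\Delta\ \text{ on }f^{-1}Y.
$$
Suppose that $\tilde f$ also has a degenerate attractor. Then $\Delta$ is $C^\infty$ on $W$ and vanishes at the points $f^{-tj}z_2$, which tend to $p$. Hence all its derivatives vanish at $p$, and $\Delta(f^{-tj}z_1)$ decays faster than any exponential in $j$. But $|\Delta(z_1)|\le\|a\|_\infty^{tj}|\Delta(f^{-tj}z_1)|$, so $\Delta(z_1)=0$. This contradiction shows that the attractor of $\tilde f$ is non-degenerate.
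\end{proof}

\section{An example, the Kaplan--Mallet-Paret--Yorke torus}\label{sec:example}

We close with a family in which degeneracy can be described completely. Let $M$ be a hyperbolic automorphism of $\T^2$ with spectral radius $\beta$, let $\beta^{-1}<\lambda<1$, and let $\varphi\in C^\infty(\T^2)$. Consider
$$
f(u,t)=(Mu,\lambda t+\varphi(u)),\qquad(u,t)\in\T^2\times\R.
$$
After modifying $f$ outside a trapping region, we may replace $\R$ by a circle. The attractor $\Lambda$ is the graph of $\Psi=\sum_{k\ge0}\lambda^k\varphi\circ M^{-k-1}$. It has a dominated splitting with vertical $E^{\ws}$, and its SRB measure $\mu$ is the lift of Haar measure. Kaplan, Mallet-Paret and Yorke \cite{KMY} studied the box dimension of this torus as a test of the conjecture.

\begin{prop}
Either $\Psi$ is $C^\infty$, or
$$
\dim_H\Lambda=\dim\mu=\dim_L\mu=3+\frac{\log\lambda}{\log\beta}.
$$
\end{prop}

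\begin{proof}
We have $\chi_u=\chi_{\sss}=\log\beta$ and $\chi_{\ws}=-\log\lambda$, which gives the value of $\dim_L\mu$. The function $\Psi$ is H\"older with exponent $-\log\lambda/\log\beta$, so $\dim_H\Lambda$ is at most this value. If $\Lambda$ is non-degenerate, the equalities follow from Theorem~\ref{thm:main}.

Suppose that $\Lambda$ is degenerate. Let $e_s$ be a stable eigenvector of $M$, with eigenvalue $\zeta=\pm\beta^{-1}$. Denote by $\partial_s$ and $\partial_u$ the derivatives along $e_s$ and along an unstable eigenvector. The bundle $E^{\sss}$ is spanned by $(e_s,S)$, where
\begin{equation}\label{eq:S}
\lambda S+\partial_s\varphi=\zeta\,S\circ M,\qquad S=-\sum_{k\ge0}\lambda^{-k-1}\zeta^k(\partial_s\varphi)\circ M^k.
\end{equation}
The series shows that every $\partial_s^mS$ is bounded, and Lemma~\ref{lem:arc} shows that every $\partial_u^mS$ is bounded. So the Fourier coefficients of $S$ decay faster than any power, and $S\in C^\infty(\T^2)$. Moreover, $S$ has mean zero. The slope of $e_s$ is a quadratic irrational, hence Diophantine, so $S=\partial_sG$ for some $G\in C^\infty(\T^2)$. By \eqref{eq:S}, the function $\lambda G+\varphi-G\circ M$ is constant along the dense stable lines, and therefore constant. After adding a constant to $G$, we get $G\circ M=\lambda G+\varphi$. The only bounded solution of this equation is $\Psi$. Thus $\Psi=G$ is $C^\infty$.
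\end{proof}

\begin{remark}
If $\Psi$ is $C^\infty$, then $\dim\mu=2<\dim_L\mu$, so the non-degeneracy assumption cannot be dropped from Theorem~\ref{thm:main}. It is not necessary for the formula, however. A linear Anosov automorphism of $\T^3$ as in Definition~\ref{def:att} is degenerate, while its SRB measure has dimension $3=\dim_L\mu$.
\end{remark}

\end{document}
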